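# Rayleigh Damping of Bloch Waves in Random Media of Arbitrary Contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rayleigh's attenuation law is proved for long waves in random composites with a finite range of dependence, in every dimension $d\ge2$. Neither the contrast nor the volume fraction is assumed small. The result covers acoustics, and also elasticity and electromagnetism with isotropic effective tensors. We expand the scattering operator in a power series in a complex coupling constant and use the series to reduce the composite to independent point scatterers. The Bloch wave with small wave vector $\xi$ decays at an explicit rate $\Gamma(\xi)$, homogeneous of degree $d+1$. Consequently a wave of wavelength $1/\varepsilon$ follows a deterministic effective equation for $o(\varepsilon^{-d})$ periods, and this time scale is sharp when $\Gamma>0$. Earlier results reach about $\varepsilon^{-d/2}$ periods.

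## 1 Introduction

A long wave crosses a random composite almost as if the material were homogeneous, but it slowly loses energy to scattering. Rayleigh [22] found that dilute small scatterers in three dimensions remove energy at a rate proportional to the fourth power of the frequency $\omega$. Einstein [10] obtained the same law for weak fluctuations of a continuum. In dimension $d$ the predicted rate is $\omega^{d+1}$. Both derivations are single scattering computations. In a dense composite neither the contrast nor the volume fraction is small, and the only small parameter is the ratio $\varepsilon$ of the microscopic length to the wavelength. To our knowledge the law has not been proved in this regime in any dimension $d\ge2$. A companion problem is to determine how long homogenization of the wave equation remains valid.

In this article both problems are solved for symmetric hyperbolic systems
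$$m(x)\,\partial_tU+iA(D)U=0,\qquad x\in\mathbb R^d,\quad d\ge2,\quad D=-i\nabla. \tag{1.1}$$
Here $U$ takes values in a finite dimensional Hilbert space $V$, and $A(\xi)=\sum_j\xi_jA_j$ is Hermitian and of constant rank for $\xi\neq0$. The material tensor $m$ is a stationary measurable random field of Hermitian matrices with $0<m_-\le m\le m_+<\infty$. Its restrictions to sets at distance greater than one are independent. The contrast $m_+/m_-$ is arbitrary. The one further hypothesis, (H) below, is that the wave speeds of the homogenized system have constant multiplicity.

We show that the acoustic Bloch eigenvalues of a crystal are replaced by resonances $\Omega(\xi)-i\Gamma(\xi)$. The width $\Gamma$ is given by Fermi's golden rule, with the fluctuation of $m$ replaced by the homogenization commutator. The exponential law holds with an algebraic error until a time $|\xi|^{-d-1-c}$, which is beyond the damping time, see Theorem 5.1. The time scale of homogenization follows in Theorem 5.2.

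The starting point is the method of Lipton and Perera [17] for periodic elastic crystals. They factor the operator into a constant coefficient operator and a bounded operator, continue the second factor to complex contrast, and control Bloch spectra by a power series with a known radius of convergence. For random media, analyticity in the contrast goes back to [15]. We apply the factorization after truncating the constant coefficient kernel at a length $L$. The radius of convergence is then bounded below independently of $L$, and the $n$th coefficient depends on the medium only within distance about $nL$. Cauchy's estimates thus become locality estimates, and these give sharp bounds on fluctuations at any contrast.

Earlier work on long time homogenization in random media is due to Benoit and Gloria [3] and to Duerinckx, Gloria and Ruf [7]. It rests on higher order correctors, of which only about $d/2$ are stationary, and it reaches about $\varepsilon^{-d/2}$ periods. Damping is invisible on that scale. The field scattered by a bounded sample is described in [13], and layered media are treated in [12]. For weak disorder, transport equations were derived formally in [23] and rigorously in [11, 18], and resonances of fibered random Schrödinger operators were studied in [9]. Static ensemble averages are studied in [5, 8, 16]. Central limit scaling for static correctors and for the commutator is known from [1, 6, 14]. We need it for a frequency dependent operator and prove it here.

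Several further ideas are borrowed. The differential equation in $L$ is of Polchinski's type [21], and its use to improve a fluctuation exponent resembles [1, 14]. Short waves are eliminated by a variant of the smooth Feshbach map [2]. For the reduced model we follow the strategy of Black, Drogin and Hernández [4] for the weakly disordered Anderson model. It combines the noncommutative Khintchine inequality, a restriction estimate, concentration and a self-consistent equation.

Section 2 introduces the Bloch operators and the representation formulas. Section 3 develops the power series, and section 4 identifies its static limit. The main theorems are stated in section 5 and applied in section 6. Sections 7 and 8 contain their proofs.

## 2 Hilbert space setting, Bloch operators and representation formulas

Write $P=\mathbb E$ and $P^\perp=1-P$, and let $\|\cdot\|_p$ be the $L^p$ norm of a random variable. For a matrix or operator $Y$, set $\operatorname{Re}Y=(Y+Y^*)/2$ and $\operatorname{Im}Y=(Y-Y^*)/2i$. Constants in $\lesssim$ may depend on $A$, on the law of $m$, and on exponents such as $p,\delta,N$.

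Let $\mathfrak h$ be the space of square integrable stationary $V$-valued functions of the medium, and let $\mathbf D$ generate translations on $\mathfrak h$. By ergodicity the kernel of $\mathbf D$ consists of the constants. The decomposition $U(x)=(2\pi)^{-d}\int e^{i\xi\cdot x}U_\xi(x)\,d\xi$, with $U_\xi\in\mathfrak h$, satisfies Plancherel's identity and turns $D$ into $\mathbf D+\xi$. Thus (1.1) becomes $U_\xi(t)=e^{-itH_\xi}U_\xi(0)$, where the Bloch operator
$$H_\xi=m^{-1}\big(A(\mathbf D)+A(\xi)\big)$$
is self-adjoint for $\langle u,v\rangle_m=\mathbb E[u^*mv]$.

For $e\in V$, let $\Phi e$ minimize $\|u\|_m$ subject to $A(\mathbf D)u=0$ and $\mathbb Eu=e$. The effective tensor and the homogenization commutator are
$$\bar m=\mathbb E[m\Phi]=\mathbb E[\Phi^*m\Phi],\qquad \Xi=(m-\bar m)\Phi .$$

**Hypothesis (H).** The eigenvalues of $\bar m^{-1}A(\xi)$ have constant multiplicity for $\xi\ne0$.

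After replacing $U$ by $\bar m^{1/2}U$ we assume $\bar m=I$. The distinct eigenvalues $\omega_j(\xi)$ of $A(\xi)$ and their projections $\Pi_j(\xi)$ are real analytic for $\xi\neq0$. Each $\omega_j$ vanishes there either identically or nowhere.

Write $m=c_0(1-b)$ with $c_0\ge1$ and $|b|\le q<1$. The analogue of the factorization in [17] is
$$A(D)-zm=(A(D)-c_0z)(1-K_zb),\qquad K_z=\Big(1-\frac{A(D)}{c_0z}\Big)^{-1}. \tag{2.1}$$
As $z\to0$ the symbol of $K_z$ tends to the orthogonal projection $K^0(\xi)$ onto $\ker A(\xi)$. The Euler equation for $\Phi$ reads $\Phi=I+K^0(\mathbf D)P^\perp b\Phi$.

For a Fourier multiplier $K$ and a stationary matrix field $\beta$ with $\|K\|\|\beta\|_\infty<1$, define
$$\Sigma=P\beta(1-KP^\perp\beta)^{-1}P. \tag{2.2}$$
This is the deterministic multiplier studied in [5, 8, 16]. If $K$ has a continuous symbol, then $\Sigma(\xi)=\mathbb E[\beta(1-K(\mathbf D+\xi)P^\perp\beta)^{-1}]$.

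**Lemma 2.1.** *We have $\|\Sigma\|\le\|\beta\|_\infty$. Set $v=\beta-\Sigma$ and $G=K(1-\Sigma K)^{-1}$. The scattering operator*
$$W=v(1-Gv)^{-1}=v(1-K\beta)^{-1}(1-K\Sigma) \tag{2.3}$$
*satisfies $\mathbb EW=0$, and $Wf=v(1-KP^\perp\beta)^{-1}f$ for deterministic $f$. If $K$ and $\beta$ are Hermitian, so are $\Sigma$ and $W$.*

*Proof.* Let $u=f+KP^\perp\beta u$, so that $Pu=f$ and $P\beta u=\Sigma f$. By orthogonality,
$$\|\Sigma f\|^2+\|P^\perp\beta u\|^2\le\|\beta\|_\infty^2\big(\|f\|^2+\|K\|^2\|P^\perp\beta u\|^2\big),$$
which bounds $\Sigma$. The identity $1-Gv=(1-K\Sigma)^{-1}(1-K\beta)$ gives (2.3). Since $(1-K\beta)u=(1-K\Sigma)f$, we get $Wf=vu$, whose mean is zero. The last assertion follows on taking adjoints. ∎

## 3 Power series for the scattering operator at complex coupling constant

In this section $b$ need not be Hermitian. Call $K$ *admissible* if $|K(\xi)|\le1$ and $|\partial^\alpha K(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. Our estimates depend on $K$ only through the $C_\alpha$. For $g=\int e^{i\xi\cdot x}d\nu(\xi)$, let $\|g\|_{\mathcal A}$ be the total variation of $\nu$.

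Fix a real even $\varphi\in C_c^\infty(B_1)$, equal to $1$ near $0$, with $\|\varphi\|_{\mathcal A}\le q^{-1/2}$. A dilate of $|B_r|^{-1}1_{B_r}*\vartheta$ will do, where $r$ is large and $\vartheta$ is smooth and even with $1_{B_{r+1}}\le\vartheta\le1_{B_{r+2}}$.

For $L\ge1$ let $K_L$ have kernel $\varphi(x/L)K(x)$. Then $\|K_L\|\le q^{-1/2}$, and $K_L(\xi)\to K(\xi)$ for $\xi\ne0$ as $L\to\infty$. A dot will denote $L\partial_L$. The kernel of $\dot K_L$ is smooth at scale $L$ and supported where $|x|\asymp L$, so $|\dot K_L(\xi)|\lesssim\langle L\xi\rangle^{-N}$.

Apply Lemma 2.1 to $K_L$ and $\beta=\zeta b$. The operators $\Sigma,G,W$ are holomorphic in $|\zeta|<q^{-1/2}$ and bounded on smaller discs uniformly in $L$. The physical value $\zeta=1$ is interior to the disc. For each $1<\rho<q^{-1/2}$, the Taylor coefficients $\Sigma_n,G_n,W_n$ have norms $\lesssim\rho^{-n}$. Also $\Sigma_0=W_0=0$.

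A random operator $Y$ is *$r$-local* if the restriction of $Yg$ to any set depends only on $g$ and the medium within distance $r$ of that set. Counting factors of $K_L$ shows that $\Sigma_n$ is $(n-1)L$-local and that $G_n$ and $W_n$ are $(n+1)L$-local.

Suppose that random variables $Y_u$ split into $M$ families of independent variables. For $p\ge2$ the Marcinkiewicz–Zygmund inequality gives
$$\Big\|\sum_u P^\perp Y_u\Big\|_p\lesssim M\Big(\sum_u\|Y_u\|_p^2\Big)^{1/2}. \tag{3.1}$$
If $Y$ is centered and $r$-local with $r\ge1$, cutting $f$ into cubes of side $r$ gives
$$\|\langle f,Yg\rangle\|_p\lesssim r^{d/2}\,\|Y\|\,\|f\|_{L^2}\|g\|_{L^\infty}. \tag{3.2}$$
Here $\|Y\|$ is the essential supremum of the operator norm, and test functions are deterministic. We now remove the factor $r^{d/2}$ for $W$. For local $Y$ set
$$[Y]_p=\sup\big\{\|\langle f,Yg\rangle\|_p:\ f\text{ compactly supported},\ \|f\|_{L^2}\le1,\ \|g\|_{\mathcal A}\le1\big\}.$$
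Composition with a deterministic local multiplier, on either side, increases $[Y]_p$ by at most the factor given by its operator norm.

**Theorem 3.1.** *There is $\rho_1>1$ such that for $2\le p<\infty$ and $1\le L\le L'$,*
$$[W_n(L)]_p\lesssim\rho_1^{-n},\qquad [W_n(L')-W_n(L)]_p\lesssim\rho_1^{-n}L^{-d/2},\qquad\|\Sigma_n(L')-\Sigma_n(L)\|\lesssim\rho_1^{-n}L^{-d}.$$

*Proof.* Put $J=(1-K_L\Sigma)^{-1}\dot K_L(1-\Sigma K_L)^{-1}$. Differentiation gives
$$\dot G=J+G\dot\Sigma G,\qquad \dot W=W\dot GW-(1+WG)\dot\Sigma(1+GW).$$
Since $\mathbb EW=0$, these combine to give
$$\dot\Sigma=\mathbb E[WJW],\qquad \dot W=WJW-\mathbb E[WJW]-WG\dot\Sigma-\dot\Sigma GW. \tag{3.3}$$

Fix $\rho$ as above and let $a_{n,p}=\rho^n[W_n]_p$. By (3.2) and Cauchy's estimate on a larger circle,
$$a_{n,p}\lesssim L^{d/2}. \tag{3.4}$$

Consider $W_iJ_lW_j$ with $i+j+l=n$. Cauchy's estimate gives $|J_l(\xi)|\lesssim\rho^{-l}\langle L\xi\rangle^{-N}$. Hence the kernel of $J_l$ has derivatives $\lesssim\rho^{-l}L^{-d-|\alpha|}$. It is supported in $|x|\le(l+1)L$. A partition of unity at scale $L$ in both variables, followed by Fourier series, yields
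$$J_l=\sum_{u\in\mathbb Z^d}\sum_\nu c_\nu\, e_{u\nu}\langle e'_{u\nu},\cdot\,\rangle,\qquad\sum_\nu|c_\nu|\lesssim n^d\rho^{-l}.$$
The functions $e_{u\nu}$ and $e'_{u\nu}$ have $\mathcal A$ norm at most $L^{-d/2}$. They are supported in balls of radius $CL$ inside $B(Lu,CnL)$.

For $f,g$ as in the definition of $[\cdot]_p$, we therefore have
$$\langle f,W_iJ_lW_jg\rangle=\sum_uY_u,\qquad Y_u=\sum_\nu c_\nu\langle f_u,W_ie_{u\nu}\rangle\langle e'_{u\nu},W_jg\rangle .$$
Here $f_u$ is the restriction of $f$ to $B(Lu,CnL)$, and $Y_u$ depends on the medium in that ball. The first factor has $L^p$ norm at most $\rho^{-i}a_{i,p}L^{-d/2}\|f_u\|_{L^2}$. The second has $L^p$ norm $\lesssim\rho^{-j}a_{j,p}$, and by locality it is surely $\lesssim\rho^{-j}(nL)^{d/2}$. Now (3.1) and Hölder's inequality give
$$\rho^n\big[W_iJ_lW_j-\mathbb E[W_iJ_lW_j]\big]_p\lesssim n^C\mu_{ij},\qquad \mu_{ij}:=\min\{a_{i,p},\,L^{-d/2}a_{i,2p}a_{j,2p}\}.$$

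To estimate the symbol of the expectation, take for $g$ a plane wave and for $f$ a normalized plane wave on a cube of side $L$. Only $O(n^d)$ of the $Y_u$ are nonzero, so
$$\rho^n\|\dot\Sigma_n\|\lesssim n^CL^{-d}\sum_{i+j\le n}a_{i,2}a_{j,2}. \tag{3.5}$$
By (3.4) and (3.5), the last two terms of (3.3) contribute at most $n^C\sum_{i+j\le n}a_{i,p}L^{-d/2}a_{j,2}$. Each summand here is $\lesssim\mu_{ij}$. Thus
$$\rho^n[\dot W_n]_p\lesssim n^C\sum_{i,j\ge1,\ i+j\le n}\mu_{ij},\qquad a_{n,p}(1)\lesssim1. \tag{3.6}$$

We use (3.6) three times, writing $\lambda=\log(eL)$. The first entry of the minimum and induction on $n$ give $a_{n,p}\le(Cn^C\lambda)^n$. Hence $a_{n,p}\lesssim L^\delta$ for $n\le\sqrt\lambda$, for every $p$ and $\delta>0$.

Next fix $s\in(1/\rho,1)$ and put $F=\sum_ns^na_{n,p}$, which is locally bounded by (3.4). Then $F$ is at most a constant plus the integral against $dL/L$ of $C\sum_{i,j}(i+j)^Cs^{i+j}\mu_{ij}$. We divide this sum into three parts.

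- Terms with $j\le\sqrt\lambda$ contribute $O(L^\delta)$, by the second entry of the minimum, (3.4) and the preceding bound.
- Terms with $i>\lambda^2$ contribute $O(1)$, by (3.4).
- The other terms contribute $\lesssim\lambda^{2C}s^{\sqrt\lambda/2}F$, by the first entry.

The last coefficient is integrable against $dL/L$. Gronwall's lemma gives $a_{n,p}\lesssim s^{-n}L^\delta$ for all $n$ and $p$.

Finally insert this bound, with $\delta=d/8$, in the second entry of the minimum. Integration gives $a_{n,p}\lesssim n^Cs^{-n}$. The theorem follows from (3.5) and (3.6), with any $1<\rho_1<s\rho$. ∎

## 4 The scattering operator in the static limit

Take $K=K^0$ and $\zeta=1$. We obtain a local approximation by setting
$$W^\flat=\sum_{n\le L}W_n(L).$$
It is centered, Hermitian and $CL^2$-local, and $\|W^\flat\|+[W^\flat]_p\lesssim1$. Put $\bar b=\mathbb E[b\Phi]=1-\bar m/c_0$.

**Lemma 4.1.** *The symbol of $\Sigma(L)$ equals $\bar b+O(L^{-d}+L|\xi|)$. The field $\Xi$ has a bounded spectral density that is continuous at the origin. In particular the limit*
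$$\mathcal Q(Z)=\lim_{R\to\infty}R^{-d}\,\mathbb E\Big[\Big(\int_{[0,R]^d}\Xi\Big)^*Z\Big(\int_{[0,R]^d}\Xi\Big)\Big] \tag{4.1}$$
*exists for every matrix $Z$.*

*Proof.* The symbols of $\Sigma(L)$ are $O(L)$-Lipschitz. By Theorem 3.1 they converge uniformly, at rate $L^{-d}$, to a continuous function $\Sigma_\infty$. Since $K^0_L(\mathbf D)P^\perp\to K^0(\mathbf D)P^\perp$ strongly on $\mathfrak h$, we have $\Sigma_\infty(0)=\bar b$.

Let $Y^\flat$ be the stationary matrix field obtained by applying $W^\flat$ to constants. By Lemma 2.1 it converges in mean square to $Y=(b-\Sigma_\infty(\mathbf D))\Phi$. Theorem 3.1 gives
$$\Big\|\int fY^\flat\Big\|_2\lesssim\|f\|_{L^2},\qquad\Big\|\int f(Y-Y^\flat)\Big\|_2\lesssim L^{-d/2}\|f\|_{L^2}.$$
So both fields have bounded spectral densities, and these differ by $O(L^{-d/2})$. The covariance of $Y^\flat$ is supported in a ball of radius $CL^2$. By Bernstein's inequality its density is $O(L^2)$-Lipschitz. Hence the density of $Y$ is continuous.

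The equation for $\Phi$ gives $\Phi-I=[(1-K^0\Sigma_\infty)^{-1}K^0](\mathbf D)Y$. Therefore
$$\Xi=-c_0\big(Y+(\Sigma_\infty(\mathbf D)-\bar b)(\Phi-I)\big)$$
is obtained from $-c_0Y$ by a bounded multiplier that tends to $I$ at the origin. ∎

Let $\ell=L^{2d+4}$ and $Q_j=\ell(j+[0,1)^d)$. Remove from $Q_j$ a boundary layer of width $C'L^2$, with $C'$ large, and call the remainder $Q_j'$. Define matrices
$$X_j=-c_0\langle1_{Q'_j},W^\flat1_{Q'_j}\rangle .$$
For large $L$ they are independent, identically distributed, centered and Hermitian, and $|X_j|\lesssim\ell^d$. Write $e_\xi(x)=e^{i\xi\cdot x}$.

**Lemma 4.2.** *We have $\|X_j\|_p\lesssim\ell^{d/2}$ and $\ell^{-d}\mathbb E[X_0ZX_0]=\mathcal Q(Z)+O(|Z|/L)$. Moreover*
$$\big\|c_0\langle1_{Q_j}e_\xi,W^\flat e_{\xi'}\rangle+e^{i(\xi'-\xi)\cdot\ell j}X_j\big\|_p\lesssim\ell^{d/2}\big(L^{-1}+L^d\ell(|\xi|+|\xi'|)\big). \tag{4.2}$$

*Proof.* Use (3.2) with $r=CL^2$. Freezing the exponentials at $\ell j$ costs $L^d\ell^{d/2}\ell(|\xi|+|\xi'|)$. By locality the remaining difference comes from a layer of volume $O(L^2\ell^{d-1})$. It costs $L^{d+1}\ell^{(d-1)/2}=\ell^{d/2}/L$. This proves (4.2).

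In particular $X_0$ is within $O(\ell^{d/2}/L)$ of $-c_0\int_{Q_0}Y^\flat$, which gives the moment bound. The covariance of $\ell^{-d/2}\int_{Q_0}Y^\flat$ is a Fejér mean of the spectral density of $Y^\flat$. It differs from the value at the origin by $O((L^2/\ell)^{1/2})$. The proof of Lemma 4.1 now gives the covariance estimate. ∎

## 5 Damping rate and the time scale of homogenization

The matrix density of states of the homogenized system is
$$\mathcal N(\omega)=\frac{|\omega|^{d-1}}{(2\pi)^d}\sum_{i:\ \omega\omega_i>0}\int_{S^{d-1}}\frac{\Pi_i(\theta)}{|\omega_i(\theta)|^d}\,d\theta .$$
Define the damping rate
$$\Gamma(\xi)=\pi\sum_{j:\ \omega_j\ne0}\omega_j(\xi)^2\;\Pi_j(\xi)\,\mathcal Q\big(\mathcal N(\omega_j(\xi))\big)\,\Pi_j(\xi). \tag{5.1}$$
It is nonnegative and homogeneous of degree $d+1$.

**Theorem 5.1 (Rayleigh's law).** *Assume (H). There are $c>0$ and a measurable Hermitian matrix function $\Omega(\xi)=A(\xi)+O(|\xi|^{3/2})$, commuting with the $\Pi_j(\xi)$, with the following property. Let $\xi\neq0$ be small, let $e\in\operatorname{ran}A(\xi)$ be a unit vector, and let $0\le t\le|\xi|^{-d-1-c}$. Then both*
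$$\mathbb E\big[e^{-itH_\xi}\Phi e\big]\qquad\text{and}\qquad\mathbb E\big[\Phi^*m\,e^{-itH_\xi}\Phi e\big]$$
*are equal to $e^{-t(i\Omega(\xi)+\Gamma(\xi))}e+O(|\xi|^c)$.*

For a simple branch with $\Gamma\gtrsim|\xi|^{d+1}$, it follows that the spectral measure of $\Phi e$, centered at $\Omega$ and scaled by $\Gamma$, converges to the Cauchy law.

For random fields on $\mathbb R^d$ write $\|U\|_m^2=\mathbb E\int U^*mU$.

**Theorem 5.2 (Time scale of homogenization).** *Assume (H) and let $\varepsilon$ be small. Let $\|u_0\|_{L^2}=1$, with $\hat u_0$ supported in $|\xi|\le\varepsilon$ and $\hat u_0(\xi)\in\operatorname{ran}A(\xi)$. Let $U$ solve (1.1) with $U(0)=\Phi u_0$, and put $u(t)=e^{-t(i\Omega(D)+\Gamma(D))}u_0$. For $0\le t\le\varepsilon^{-d-1-c}$ the following hold.*

1. $\|\mathbb EU(t)-u(t)\|_{L^2}\lesssim\varepsilon^c$.
2. $\|U(t)-\Phi\,e^{-it\Omega(D)}u_0\|_m^2\lesssim\varepsilon^c+\varepsilon^{d+1}t$.
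3. *The minimum of $\|U(t)-\Phi v\|_m^2$ over deterministic $v\in L^2$ equals $1-\|u(t)\|_{L^2}^2+O(\varepsilon^c)$.*

One period has length of order $1/\varepsilon$, so part 2 gives homogenization for $o(\varepsilon^{-d})$ periods. Suppose that $\Gamma\ge\gamma|\xi|^{d+1}$ on $\operatorname{ran}A(\xi)$ with $\gamma>0$, and that $\hat u_0$ is supported in $\varepsilon/2\le|\xi|\le\varepsilon$. At $t=T\varepsilon^{-d-1}$ the minimum in part 3 is at least $1-e^{-2^{-d}\gamma T}-O(\varepsilon^c)$. Thus no deterministic profile describes the wave on that time scale.

**Remark 5.3.** The dispersion relation $\Omega$ is constructed in section 8 and does not depend on the data or on $t$. We do not compute its expansion in $\xi$, and we do not track how constants depend on the contrast.

The proofs of Theorems 5.1 and 5.2 are completed in section 8.

## 6 Damping rates for acoustic, elastic and dielectric composites

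For a stationary field $Y$, write $\mathcal S(Y)=\lim_{R\to\infty}R^{-d}\,\mathbb E|\int_{[0,R]^d}P^\perp Y|^2$.

Consider $\varrho\,\partial_t^2u=\nabla\cdot(a\nabla u)$ with $a$ real and symmetric. This is (1.1) with $U=(\partial_tu,a\nabla u)$ and $m=\operatorname{diag}(\varrho,a^{-1})$. The nonzero frequencies are $\pm(\xi\cdot\bar a\xi/\bar\varrho)^{1/2}$, so (H) always holds.

Choose coordinates in which $\bar\varrho=1$ and $\bar a=I$. The propagating eigenvectors are then $(1,\pm\theta)/\sqrt2$. Let $\phi_e$ be the usual corrector in the direction $e=\xi/|\xi|$. On $\operatorname{ran}A(\xi)$, formula (5.1) becomes
$$\Gamma(\xi)=\frac{\pi|\xi|^{d+1}}{4(2\pi)^d}\int_{S^{d-1}}\Big(\mathcal S(\varrho)+\mathcal S\big(\theta\cdot(a-\bar a)(e+\nabla\phi_e)\big)\Big)\,d\theta .$$
The cross term is odd in $\theta$ and drops out.

The Lamé system has the same form, with $U$ consisting of velocity and stress and $m=\operatorname{diag}(\varrho,\mathbf C^{-1})$. Hypothesis (H) holds when the effective elasticity tensor is isotropic.

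**Corollary 6.1.** *In both cases $\Gamma(\xi)\gtrsim\mathcal S(\varrho)|\xi|^{d+1}$ on $\operatorname{ran}A(\xi)$. If $\mathcal S(\varrho)>0$, the time scale in Theorem 5.2 is sharp at every contrast.*

*Proof.* Conjugation by $\operatorname{diag}(1,-1)$ sends $A(\theta)$ to $A(-\theta)$, so $\mathcal N$ is block diagonal. The field $\Xi$ is also block diagonal, with velocity block $\varrho/\bar\varrho-1$. The velocity block of $\sum_{\pm\omega_i>0}\Pi_i$ is $I/2$, so that of $\mathcal N(\omega)$ is $\gtrsim|\omega|^{d-1}$. Each propagating eigenvector has half its energy in the velocity. Discarding the stress block in (5.1) gives the bound. ∎

Next consider Maxwell's equations in $\mathbb R^3$ with permeability $1$ and permittivity $\mathsf e=1+(k-1)1_{\mathcal D}$. Assume that the random set $\mathcal D$ is statistically isotropic, so that (H) holds. Let $E$ be the electrostatic field whose mean is a unit vector.

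**Corollary 6.2.** *For every $k>0$, the energy extinction per unit length is*
$$2\bar{\mathsf e}^{1/2}\,\Gamma=\frac{\omega^4}{6\pi}\,\mathcal S\big((\mathsf e-\bar{\mathsf e})E\big).$$
*If $\mathcal S(1_{\mathcal D})>0$, it is positive for all $k$ outside a discrete subset of $(0,\infty)$.*

*Proof.* The electric block of $\mathcal N$ is $\bar{\mathsf e}^{3/2}\omega^2I/(6\pi^2)$, and the normalized commutator is $(\mathsf e-\bar{\mathsf e})E/\bar{\mathsf e}$. Half the energy of a plane wave is electric, so (5.1) gives the formula.

The bound on the spectral density in Lemma 4.1 uses only $|b|\le q$. It therefore holds locally uniformly for complex $k$ near the positive axis. Write the finite volume variances as bilinear expressions in the field. They are then holomorphic in $k$ and locally bounded. By Vitali's theorem their limit is analytic, and it equals $(k-1)^2\mathcal S(1_{\mathcal D})+O(|k-1|^3)$. Its zeros are therefore isolated. ∎

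Corollary 6.2 is Einstein's formula with the exact local field in place of the applied field.

## 7 Point scatterer representation of the solution operator

Let $\varepsilon$ be the length of the wave vector in Theorem 5.1. Multiply lengths and times by $\varepsilon$, so that this vector has length one. The original units will be called microscopic.

We treat positive frequencies. Negative ones follow on replacing $A$ by $-A$ and taking adjoints in (8.5) below. Fix a compact interval $\mathcal I\subset(0,\infty)$ whose interior contains all positive $\omega_i(\theta)$ with $|\theta|=1$. Let $z$ range over a small complex neighborhood of $\mathcal I$.

Choose $\Lambda>2$ so that the nonzero eigenvalues of $A(\xi)$ exceed $2c_0|z|$ in modulus for $|\xi|\ge\Lambda/4$. Take $\chi\in C_c^\infty(B_{2\Lambda})$ with $0\le\chi\le1$ and $\chi=1$ on $B_\Lambda$, and write $\chi$ also for $\chi(D)$. Let $\mathcal H_0$ be the space of $L^2$ fields with Fourier support in $\overline B_{2\Lambda}$.

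The multiplier $K^\sharp=(1-\chi^2)K_z$ is admissible in microscopic units, uniformly in $\varepsilon$ and $z$. From now on $\Sigma,G,v,W$ are the operators of Lemma 2.1 for $K^\sharp$ and $b$. Define
$$m_\varepsilon=c_0(1-\Sigma),\qquad B(\xi,z)=-c_0z\,(1-\Sigma K^\sharp)(K_z^{-1}-\Sigma).$$
These are holomorphic in $z$. They are Hermitian for real $z$, because the product in $B$ equals $K_z^{-1}-(2-\chi^2)\Sigma+\Sigma K^\sharp\Sigma$. For $|\xi|\le\Lambda$ we have $B=A-zm_\varepsilon$. For $\Lambda\le|\xi|\le2\Lambda$ we have $|K_z|\le1$, so $B^{-1}$ is bounded there.

**Lemma 7.1.** *We have $\|m_\varepsilon(\cdot,z)-I\|_{C^3(B_{2\Lambda})}\lesssim\varepsilon^{1/2}$. For $z=\omega+i\eta$ with $\omega\in\mathcal I$ and small $\eta>0$, the inverse*
$$\mathcal R=\big(B(D,z)+c_0z\,\chi W\chi\big)^{-1}$$
*exists on $\mathcal H_0$, with $\|\mathcal R\|\lesssim\eta^{-3}$. If $\hat f$ and $\hat g$ are supported in $B_\Lambda$, then $\langle f,\mathcal Rg\rangle=\langle f,(A(D)-zm)^{-1}g\rangle$.*

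*Proof.* In microscopic units $|K^\sharp-K^0|\lesssim\min(1,\varepsilon/|\xi|)$. Since $d\ge2$, this gives
$$\|K_L^\sharp-K_L^0\|\lesssim\varepsilon L. \tag{7.1}$$
The corresponding coefficients $\Sigma_n$ and $W_n$ then differ in norm by $O(\rho^{-n}\varepsilon L)$. Apply Theorem 3.1 with $L'\to\infty$, and Lemma 4.1, both with $L=\varepsilon^{-1/3}$. In scaled units we obtain $m_\varepsilon=I+O(\varepsilon^{2/3})$ on $B_{3\Lambda}$. All derivatives of $K^\sharp$ are bounded in these units. By the formula for $\Sigma(\xi)$, so are those of $m_\varepsilon$. Interpolation gives the first claim.

It follows that $\operatorname{Im}(zm_\varepsilon)\ge\eta/2$ on $B_\Lambda$. Hence $G_1=(K_z^{-1}-\Sigma)^{-1}$ exists, with norm $\lesssim1/\eta$. Put $B_1=-B/(c_0z)$. Direct multiplication gives $G_1-G=\chi^2B_1^{-1}$.

By (2.1), the operator $\mathcal G=-c_0z(A(D)-zm)^{-1}$ equals $(G_1^{-1}-v)^{-1}$. Let $T=v+v\mathcal Gv=v(1-G_1v)^{-1}$. Then
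$$\mathcal G=G_1+G_1TG_1,\qquad T-W=W(G_1-G)T=T(G_1-G)W .$$
Consequently $B_1^{-1}+B_1^{-1}\chi T\chi B_1^{-1}$ is the inverse of $B_1-\chi W\chi$. On $B_\Lambda$ we have $\chi=1$ and $B_1^{-1}=G_1$, which gives the last claim. ∎

Fix $\omega\in\mathcal I$. For $\varepsilon^d\le\eta_0\le\varepsilon^{d-1/2}$ introduce on $\mathcal H_0$ the scalar weight
$$w(\xi)=\big|(B(\xi,\omega)-i\eta_0)^{-1}\big|,\qquad M=w(D)^{1/2}.$$
It satisfies $1\lesssim w\le1/\eta_0$.

**Lemma 7.2.** *There is $\kappa\in(0,1/20]$, independent of $\varepsilon,\eta_0,\omega$, such that*
$$\int_{B_{2\Lambda}} w\lesssim\log(1/\varepsilon),\qquad\|Mf\|_{L^4}^4\lesssim\varepsilon^\kappa\eta_0^{-1}\|f\|_{L^2}^4 .$$

*Proof.* Work on a compact annulus in $B_\Lambda\setminus\{0\}$. The Riesz projection of $B(\xi,\omega)$ near $\omega_i(\xi)-\omega$ is within $O(\varepsilon^{1/2})$ of $\Pi_i$ in $C^1$. In a local orthonormal frame, the corresponding block is $(\omega_i-\omega)I$ plus a matrix of $C^1$ norm $O(\varepsilon^{1/2})$. By Weyl's inequality each of its ordered eigenvalues differs from $\omega_i-\omega$ by $O(\varepsilon^{1/2})$ in Lipschitz norm.

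If $\omega_i>0$, such an eigenvalue vanishes on a surface $\{s(\theta)\theta\}$. The function $s$ is within $O(\varepsilon^{1/2})$ of $s_0=\omega/\omega_i(\theta)$ in Lipschitz norm. Hence $w\lesssim1+\sum_sw_s$, a finite sum, where
$$w_s\big(t\,s(\theta)\theta\big)=\frac{1_{[1/2,2]}(t)}{\eta_0+|t-1|}.$$
This proves the first bound. It also shows that the kernel of $w_s(D)$ is $\lesssim\log(1/\varepsilon)\sup_{1/2\le t\le2}|\sigma(tx)|$, where
$$\sigma(x)=\int_{S^{d-1}}s^d\,e^{i|x|\psi}\,d\theta,\qquad\psi=s(\theta)\,\theta\cdot x/|x| .$$

Define $\psi_0$ in the same way from $s_0$. These functions form a compact subset of a finite dimensional space of analytic functions on the connected sphere, and none is constant. The sublevel set estimate for functions of finite type gives $|\{|\nabla\psi_0|\le y\}|\lesssim y^{\kappa_1}$, uniformly, for some $\kappa_1\in(0,1]$.

With $Y=\nabla\psi_0/(|\nabla\psi_0|^2+y^2)$ we have
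$$1=Y\cdot\nabla\psi+\frac{y^2}{|\nabla\psi_0|^2+y^2}+O(\varepsilon^{1/2}/y).$$
Insert this in $\sigma$ and integrate the first term by parts. The result is
$$|\sigma(x)|\lesssim y^{-2}|x|^{-1}+y^{\kappa_1/2}+\varepsilon^{1/2}/y .$$

Take $y=\varepsilon^{1/32}$. For small $\kappa$ the kernel is then $O(\varepsilon^\kappa)$ on $|x|\ge\varepsilon^{-1/8}$. Its restriction to $|x|<\varepsilon^{-1/8}$ has $L^1$ norm $\lesssim1/\eta_0$ and $L^2$ norm $\lesssim(\varepsilon^\kappa/\eta_0)^{1/2}$. The outer part therefore has norm $\lesssim\varepsilon^\kappa$ from $L^1$ to $L^\infty$ and $\lesssim1/\eta_0$ on $L^2$. Interpolation and Young's inequality give $\|w_s(D)\|_{L^{4/3}\to L^4}\lesssim(\varepsilon^\kappa/\eta_0)^{1/2}$. The $TT^*$ argument finishes the proof, with Bernstein's inequality for the constant term. ∎

We now fix the parameters by
$$\ell^d=\varepsilon^{-\kappa/40},\quad L=\ell^{1/(2d+4)},\quad\Theta=L^{1/20}=:\varepsilon^{-c},\quad h=\varepsilon\ell,\quad\eta_0=\varepsilon^d\Theta,\quad\eta=\varepsilon^d/\Theta,$$
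and put $z=\omega+i\eta$. Let $\iota_j:V\to\mathcal H_0$ be the adjoint of $u\mapsto(\chi u)(hj)$. By Poisson summation, $h^d\sum_j\iota_j\iota_j^*=\chi^2$, and $h^d\sum_j|u(hj)|^4=\|u\|_{L^4}^4$ for $u\in\mathcal H_0$. The point scatterer model is
$$x_j=\omega\varepsilon^dX_j,\qquad\mathcal V=\sum_j\iota_jx_j\iota_j^*,\qquad R=\big(B(D,\omega)-\mathcal V-i\eta\big)^{-1}. \tag{7.2}$$
Here $|x_j|\lesssim h^d$. The operator $B(D,\omega)-\mathcal V$ is self-adjoint, so $\|R\|\le1/\eta$.

To compare $R$ with $\mathcal R$ in infinite volume we use the trace per unit volume. Consider bounded random operators $Y$ on $\mathcal H_0$ that are covariant under $h\mathbb Z^d$. Sampling embeds $\mathcal H_0$ in $\ell^2(h\mathbb Z^d;V)$, and $\mathbb EY$ is a multiplier $\bar Y(\xi)$. The formula
$$\tau(Y)=h^{-d}\,\mathbb E\operatorname{tr}Y_{00}=(2\pi)^{-d}\int\operatorname{tr}\bar Y(\xi)\,d\xi$$
defines a trace with $\tau(1)\lesssim1$. The norms $\|Y\|_{\tau,p}=\tau(|Y|^p)^{1/p}$ satisfy Hölder's inequality, and the conditional expectation $Y\mapsto\mathbb EY$ contracts them [20]. For deterministic $\psi$ and $p\ge2$, Jensen's inequality gives
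$$\mathbb E\|Y\psi\|^p\le\|\psi\|^{p-2}\,\mathbb E\langle\psi,|Y|^p\psi\rangle\le\|\psi\|^{p-2}\|\hat\psi\|_{L^\infty}^2\|Y\|_{\tau,p}^p. \tag{7.3}$$

We write $Y\prec a$ if $\|Y\|_{\tau,p}\lesssim\varepsilon^{-\delta}a$ for all $p<\infty$ and $\delta>0$. For random variables the same notation refers to $\|\cdot\|_p$.

**Lemma 7.3.** *We have $M\mathcal VM\prec\Theta^{-1/2}$ and $M(c_0z\chi W\chi+\mathcal V)M\prec L^{-1}$.*

*Proof.* Let $r\ge1$ be a multiple of $h$. Consider a stationary family of centered forms $Y_u$, $u\in\mathbb Z^d$, uniformly bounded on $H^{d+1}$. Suppose that $Y_u$ depends on the medium and the test functions only in $B(ru,Cr)$, and that
$$\|Y_u(e_\xi,e_{\xi'})\|_p\le\sigma\langle\xi\rangle\langle\xi'\rangle .$$
We claim that for even $p$,
$$\Big\|\sum_uM\chi Y_u\chi M\Big\|_{\tau,p}\lesssim r^d\log(1/\varepsilon)\,\sigma\,\eta_0^{-1/2}. \tag{7.4}$$

Choose smooth cutoffs $\theta_u$ equal to one on these balls, and put $E_u=\langle D\rangle^{d+1}\theta_u\chi M$. The $u$th summand is $T_u=E_u^*N_uE_u$, where $N_u=\langle D\rangle^{-d-1}Y_u\langle D\rangle^{-d-1}$. Bounding $\|N_u\|$ by the $L^2$ norm of its Fourier kernel gives $\mathbb E\|N_u\|^p\lesssim\sigma^p$. Also
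$$\sum_uE_u^*E_u\lesssim1/\eta_0,\qquad\|E_u\|^2\le\operatorname{Tr}E_u^*E_u\lesssim r^d\log(1/\varepsilon).$$

The noncommutative Khintchine inequality [19] states that, for independent signs and $2\le p<\infty$,
$$\mathbb E_\pm\operatorname{Tr}\Big|\sum\pm T_u\Big|^p\le C_p\Big(\operatorname{Tr}\big(\sum T_u^*T_u\big)^{p/2}+\operatorname{Tr}\big(\sum T_uT_u^*\big)^{p/2}\Big).$$
Apply it to the indices in a finite box, after splitting them into boundedly many independent families and symmetrizing. Both sums on the right are at most $\sum a_uE_u^*E_u$, with $a_u=\|E_u\|^2\|N_u\|^2$. Jensen's inequality in an eigenbasis gives
$$\operatorname{Tr}\Big(\sum a_uE_u^*E_u\Big)^{p/2}\le\Big\|\sum E_u^*E_u\Big\|^{p/2-1}\sum a_u^{p/2}\operatorname{Tr}E_u^*E_u .$$
Divide by the volume of the box and let the box grow. The partial sums are uniformly bounded and converge strongly, together with their adjoints. So the expected diagonal entries of $|\sum T_u|^p$ far from the boundary converge to their infinite volume value. The other entries are nonnegative. This proves (7.4).

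In scaled units the kernel of $K^\sharp$ decays faster than any power. Thus $W$ differs in norm by $O(\varepsilon^N)$, for every $N$, from
$$W^\natural=\sum_{n\le\varepsilon^{-\delta}}W_n(L'),$$
formed from $K^\sharp$ with microscopic cutoff $L'=\varepsilon^{-1-\delta}$. Theorem 3.1, (7.1) and (3.2) give, in microscopic units,
$$[W^\natural-W^\flat]_p\lesssim L^{-d/2}+\varepsilon L^{1+d/2}\lesssim1/L .$$

Take $r\asymp\varepsilon^{-2\delta}$ and cubes $C_u=r(u+[0,1)^d)$. For the second assertion use
$$Y_u(f,g)=c_0z\langle1_{C_u}f,W^\natural g\rangle+\sum_{hj\in C_u}f(hj)^*x_jg(hj).$$
A plane wave of scaled amplitude one has microscopic amplitude $\varepsilon^{d/2}$. Replacing $zW^\natural$ by $\omega W^\flat$ therefore costs $r^{d/2}\varepsilon^{d/2}/L$. What remains is a sum of $(r/h)^d$ terms, each of them $\omega\varepsilon^d$ times the expression in (4.2) at frequencies $\varepsilon\xi,\varepsilon\xi'$. By (3.1) and $L^dh\le1/L$, we may take $\sigma\lesssim r^{d/2}\varepsilon^{d/2}/L$.

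For the first assertion keep only the sum over $j$. Lemma 4.2 gives $\sigma\lesssim r^{d/2}\varepsilon^{d/2}$. Since $\varepsilon^{d/2}\eta_0^{-1/2}=\Theta^{-1/2}$ and $\delta$ is arbitrary, both assertions follow. ∎

**Theorem 7.4.** *We have $M^{-1}RM^{-1}\prec\Theta^2$ and $M^{-1}(\mathcal R-R)M^{-1}\prec\Theta^4/L$.*

*Proof.* Let $R_0$ be the resolvent (7.2) with $\eta_0$ in place of $\eta$. The multiplier $M^{-2}(B(D,\omega)-i\eta_0)^{-1}$ has norm at most one. Expand $M^{-1}R_0M^{-1}$ in powers of $M\mathcal VM$ to a fixed order $N$. By Lemma 7.3 and Hölder's inequality, each term is $\prec1$ and the remainder is $\prec\Theta^{-N/2}/\eta_0$. Taking $N$ large gives $M^{-1}R_0M^{-1}\prec1$.

Since $R_0^*R_0=R_0R_0^*=\operatorname{Im}R_0/\eta_0$, both $R_0M^{-1}$ and $M^{-1}R_0$ are $\prec\eta_0^{-1/2}$. Two applications of the resolvent identity give $R=R_0+R_0YR_0$ with $\|Y\|\lesssim\eta_0^2/\eta$. This proves the first bound.

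The difference $B(\xi,z)-B(\xi,\omega)+i\eta$ is $O(\varepsilon^{1/2}\eta)$ on $B_\Lambda$. Elsewhere it is $O(\eta)$, and there $w\lesssim1$. With Lemma 7.3 this gives $M(\mathcal R^{-1}-R^{-1})M\prec1/L$. Expand $\mathcal R$ about $R$ to a fixed high order. Each step gains a factor $\Theta^2/L$, and $\|\mathcal R\|\lesssim\eta^{-3}$ controls the remainder. ∎

## 8 Derivation of the damping rate and the time scale

Put $g=\iota_0^*R\iota_0$ and $\bar g=\mathbb Eg$, and define
$$S=h^{-d}\,\mathbb E[x_0\bar gx_0],\qquad G_*(\xi)=\big(B(\xi,\omega)-i\eta-\chi^2S\big)^{-1}.$$
Since $\operatorname{Im}g\ge0$ and $x_0$ is Hermitian, $\operatorname{Im}S\ge0$. Hence $|G_*|\le1/\eta$.

**Lemma 8.1.** *The symbol of $\mathbb ER$ is $G_*(I+O(\varepsilon^{\kappa/5}))$. Also $|S|\lesssim\varepsilon^d\Theta^3$ and $|G_*|\lesssim\Theta^4w$.*

*Proof.* Apply (7.3) to the columns of $M\iota_0$, with $p$ large. Theorem 7.4 and Lemma 7.2 give
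$$|g|\prec\Theta^2,\qquad\|\chi R\iota_0\|_{L^4}^4+\|\chi R^*\iota_0\|_{L^4}^4\prec\Theta^8\varepsilon^\kappa/\eta_0. \tag{8.1}$$
The bound on $S$ follows from Lemma 4.2. The bound on $G_*$ then follows from the resolvent identity with $(B-i\eta_0)^{-1}$.

Let $R^j$ be $R$ with $x_j$ set to zero, and let $r_j=\iota_j^*R^j\iota_j$. Then
$$\iota_j^*R=\iota_j^*R^j+r_jx_j\,\iota_j^*R,\qquad|r_jx_j|\lesssim h^d/\eta=\ell^d\Theta\le\varepsilon^{-\kappa/20}. \tag{8.2}$$
We also have $R-R^j=R\iota_jx_j\iota_j^*R^j$. The Efron–Stein inequality, (8.2) and (8.1) give
$$\mathbb E|g-\bar g|^2\lesssim\sum_j\mathbb E|\iota_0^*(R-R^j)\iota_0|^2\lesssim h^{2d}\varepsilon^{-\kappa/10}\,\mathbb E\sum_j|\iota_0^*R\iota_j|^2|\iota_j^*R\iota_0|^2\lesssim\varepsilon^{\kappa/2}.$$
By (8.2), $|r_0|\lesssim\varepsilon^{-\kappa/20}|g|$ and $g-r_0=r_0x_0g$. Hence $\|r_0-\bar g\|_2\lesssim\varepsilon^{\kappa/4}$.

If $F_j$ is a centered function of $x_j$, then independence and (8.2) give
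$$\mathbb E[F_j\,\iota_j^*R]=\mathbb E[F_jr_jx_j\,\iota_j^*R].$$
Use this first for $x_j$ and then for $F_j=x_j\bar gx_j-h^dS$. We obtain
$$\mathbb E[x_j\iota_j^*R]=h^dS\,\iota_j^*\mathbb ER+\mathbb E[y_j\iota_j^*R],\qquad y_j=x_j(r_j-\bar g)x_j+F_jr_jx_j,$$
with $\|y_j\|_2\lesssim h^{2d}\varepsilon^{\kappa/4}$. By Cauchy–Schwarz in $j$ and in probability,
$$\Big\|\sum_j\iota_j\,\mathbb E[y_j\iota_j^*R]\Big\|\le h^{-d}\|y_0\|_2/\eta\lesssim\varepsilon^{\kappa/5}.$$
Taking expectations in $(B-\mathcal V-i\eta)R=1$ finishes the proof. ∎

Let $B_0$ be $B$ with $\Sigma$ replaced by $\bar b$, so that $B_0(\xi,\omega)=A(\xi)-\omega$ for $|\xi|\le\Lambda$. Define
$$g_0(\omega)=(2\pi)^{-d}\int\chi^2\,\big(B_0(\xi,\omega)-i0\big)^{-1}d\xi .$$
Polar coordinates show that $g_0$ is smooth on $\mathcal I$ and that $\operatorname{Im}g_0=\pi\mathcal N$.

**Lemma 8.2.** *We have $S=\varepsilon^d\big(\omega^2\mathcal Q(g_0(\omega))+O(1/L)\big)$.*

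*Proof.* Lemmas 7.2 and 8.1 give $\bar g=(2\pi)^{-d}\int\chi^2G_*+O(\varepsilon^{\kappa/6})$. Away from the surfaces $\omega_i(\xi)=\omega$ we have $G_*=B_0^{-1}+O(\varepsilon^{1/2})$. Near them we integrate along rays. It suffices to consider
$$\int\psi(s)F(s)^{-1}ds,\qquad F(s)=s^{-1}G_*(s\theta)^{-1},\qquad\psi\in C_c^\infty(0,\Lambda).$$
On the support of $\psi$ we have $\operatorname{Im}F<0$. Moreover $F$ is within $O(\varepsilon^{1/2})$ in $C^3$ of $F_0=A(\theta)-\omega/s$, and $F_0'=\omega/s^2>0$.

Extend $F$ and $\psi$ to $s-iy$ by their second order Taylor polynomials at $s$. For small $y>0$ we have $\operatorname{Im}F\le-c'y$ with $c'>0$, while $\bar\partial F$ and $\bar\partial\psi$ are $O(y^2)$. Thus $\bar\partial(\psi F^{-1})$ is bounded. By Stokes' formula, moving the integral to depth $y$ costs $O(y)$. The same holds for $F_0-i0$.

At depth $y$ the two integrands differ by $O(\varepsilon^{1/2}y^{-2})$. Taking $y=\varepsilon^{1/6}$ gives $\bar g=g_0(\omega)+O(\varepsilon^{\kappa/6})$. Now apply Lemma 4.2. ∎

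**Proof of Theorem 5.1.** Let $\mathsf R(\xi,z)$ be the symbol of $\mathbb E(A(D)-zm)^{-1}$. By Lemma 7.1, Theorem 7.4 and Lemma 8.1, the function $(\mathsf R-G_*)/w$ is $O(\varepsilon^{-\delta}\Theta^4/L)$ in every $L^p(B_\Lambda)$ with $p<\infty$. The resolvent identity shows that its Lipschitz constant is at most a fixed power of $1/\varepsilon$. Taking $p$ large gives the pointwise bound
$$|\mathsf R(\xi,\omega+i\eta)-G_*(\xi)|\lesssim\Theta^5L^{-1}w(\xi). \tag{8.3}$$

Fix $|\xi|=1$ and a positive frequency $\omega_j=\omega_j(\xi)$, with projection $\Pi$ of rank $n$. We restrict $\omega$ to the window $|\omega-\omega_j|\le1/L$.

Since $\partial_\omega B=-I+O(\varepsilon^{1/2})$, exactly $n$ eigenvalues of $B(\xi,\omega)$ cross zero in the window. They do so at points $\lambda_1,\dots,\lambda_n=\omega_j+O(\varepsilon^{1/2})$. Choose unit null vectors $v_i$, orthonormal where the $\lambda_i$ coincide. Then
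$$B(\xi,\omega)v_i=(\lambda_i-\omega)\big(v_i+O(\varepsilon^{1/2})\big).$$
Setting $\omega=\lambda_k\ne\lambda_i$ and pairing with $v_k$ gives $\langle v_k,v_i\rangle=O(\varepsilon^{1/2})$. So the $v_i$ lie within $O(\varepsilon^{1/2})$ of an orthonormal basis $u_i$ of $\operatorname{ran}\Pi$.

Define $\tilde\Omega u_i=\lambda_iu_i$, and $\tilde\Omega=A(\xi)$ on $\ker\Pi$. Throughout the window,
$$B(\xi,\omega)=\big(I+O(\varepsilon^{1/2})\big)(\tilde\Omega-\omega)\big(I+O(\varepsilon^{1/2})\big).$$
Put $S_j=\omega_j^2\mathcal Q(g_0(\omega_j))$. Lemma 8.2 gives
$$G_*=\big(I+O(\varepsilon^{1/2})\big)\big(\tilde\Omega-z-\varepsilon^dS_j+O(\varepsilon^d/L)\big)^{-1}\big(I+O(\varepsilon^{1/2})\big).$$
On $\operatorname{ran}\Pi$ set
$$\Omega_j=\Pi(\tilde\Omega-\varepsilon^d\operatorname{Re}S_j)\Pi,\qquad\Gamma_j=\varepsilon^d\,\Pi(\operatorname{Im}S_j)\Pi,\qquad\mathsf R_0(z)=(\Omega_j-i\Gamma_j-z)^{-1}\Pi .$$

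Let $\tilde w=(\eta_0+\min_i|\omega-\lambda_i|)^{-1}$. Then $w\lesssim\tilde w$ and $|\mathsf R_0|\lesssim\min(1/\eta,\Theta^2\tilde w)$. The block of $\tilde\Omega-z$ on $\ker\Pi$ has a bounded inverse. The Schur complement formula therefore gives $G_*=\mathsf R_0+O(\Theta^3\tilde w/L+\Theta)$. Combining this with (8.3),
$$\int_{|\omega-\omega_j|\le1/L}\big|\mathsf R(\xi,\omega+i\eta)-\mathsf R_0(\omega+i\eta)\big|\,d\omega\lesssim\Theta^6/L. \tag{8.4}$$

Let $H=\varepsilon^{-1}H_{\varepsilon\xi}$ be the scaled Bloch operator. Then $\mathsf R(\xi,\cdot)$ is the Stieltjes transform of the positive matrix measure $\mu$ defined by $\int f\,d\mu=\mathbb E[f(H)m^{-1}]$. Likewise $\mathsf R_0$ is the Stieltjes transform of a positive matrix measure $\mu_0$, with
$$\int e^{-it\omega}d\mu_0=e^{-t(i\Omega_j+\Gamma_j)}\Pi=e^{-it\omega_j}\Pi+O(\varepsilon^{1/2}t),\qquad t\ge0 .$$
In particular $\mu_0$ has mass $O(\varepsilon^{1/2}L)$ outside the middle half of the window.

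Let $0\le\phi\le1$ be $O(L)$-Lipschitz, supported in the window, and equal to one on its middle half. The imaginary parts of the two transforms in (8.4) are $\pi$ times the Poisson integrals of $\mu$ and $\mu_0$. Poisson smoothing multiplies $\int e^{-it\omega}\phi\,d\mu$ by $e^{-\eta t}$, up to an error $O((\eta L)^{1/2})$. The same is true for $\mu_0$. Hence
$$\mathbb E\big[e^{-itH}\phi(H)m^{-1}\big]=e^{-t(i\Omega_j+\Gamma_j)}\Pi+O(\Theta^6/L),\qquad0\le t\le1/\eta. \tag{8.5}$$
This also holds with $\phi^2$ in place of $\phi$.

It remains to replace $\phi(H)m^{-1}e$ by $\Phi e$. We return to microscopic units for $\mathbf D$. For any unit vector $e'\in V$, the Euler equation gives
$$m\Phi e'-e'=(1-K^0(\mathbf D))\,\Xi e' .$$
By Lemma 4.1, the part of this field with $|\mathbf D|\le\varepsilon^{1/2}$ has norm $O(\varepsilon^{d/4})$. The other part equals $A(\mathbf D)y$ with $\|y\|\lesssim\varepsilon^{-1/2}$. If $u$ lies in a spectral subspace $|H|\le C$, then $\|A(\mathbf D)u\|\lesssim\varepsilon\|u\|$. For such $u$ we conclude that
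$$\big|\mathbb E[\Phi^*mu]-\mathbb Eu\big|\lesssim\varepsilon^{1/2}\|u\|. \tag{8.6}$$

Take a unit vector $e\in\operatorname{ran}\Pi$ and $u=\phi(H)m^{-1}e$. By (8.5) at $t=0$ and (8.6), both $\|u\|_m^2$ and $\langle\Phi e,u\rangle_m$ equal $1+O(\Theta^6/L)$. Since $\|\Phi e\|_m=1$,
$$\|u-\Phi e\|_m\lesssim\Theta^3L^{-1/2}\le\varepsilon^c .$$
Unitarity, (8.5), and (8.6) applied to $e^{-itH}u$ now give both assertions in scaled units.

In microscopic units the time range is $t\le(\varepsilon\eta)^{-1}=\varepsilon^{-d-1-c}$. Set $\Omega(\varepsilon\xi)=\varepsilon\sum_j\Omega_j$, summing over the nonzero branches and choosing the vectors $u_i$ measurably. Then $\Omega(\varepsilon\xi)=A(\varepsilon\xi)+O(\varepsilon^{3/2})$. Because $\operatorname{Im}g_0=\pi\mathcal N$, the matrix $\varepsilon\sum_j\Gamma_j$ is exactly $\Gamma(\varepsilon\xi)$ of (5.1). ∎

**Proof of Theorem 5.2.** By Theorem 5.1 and Plancherel's identity, both $\mathbb EU(t)$ and $\tilde u(t)=\mathbb E[\Phi^*mU(t)]$ are within $O(\varepsilon^c)$ of $u(t)$ in $L^2$. This gives part 1.

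Conservation of energy and $\mathbb E[\Phi^*m\Phi]=I$ give, for deterministic $v$,
$$\|U(t)-\Phi v\|_m^2=1+\|v\|_{L^2}^2-2\operatorname{Re}\langle v,\tilde u(t)\rangle .$$
The minimum is attained at $v=\tilde u(t)$, which proves part 3. For $v=e^{-it\Omega(D)}u_0$, Duhamel's formula gives $\|v-u(t)\|_{L^2}\lesssim\varepsilon^{d+1}t$, which proves part 2. ∎
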